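\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Question}{Open problem}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\newcommand\n{\mathbf{n}}
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\bP{\mathbf{P}}
\newcommand\bE{\mathbf{E}}
\newcommand\bA{\mathbf{A}}
\newcommand\bB{\mathbf{B}}
\newcommand\bC{\mathbf{C}}
\newcommand\e{\mathbf{e}}
\newcommand\fg{\mathfrak{g}}
\newcommand\fa{\mathfrak{a}}
\newcommand\fb{\mathfrak{b}}
\newcommand\one{\mathbf{1}}
\newcommand\Esc{\mathrm{Esc}}
\newcommand\la{\langle}
\newcommand\ra{\rangle}

\title{The Ginzburg--Landau equation and the van der Waals interface profile for the Ising model in dimensions $d>4$}
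\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the nearest-neighbour Ising model on $\Z^d$ with $d>4$, on either side of its critical point, with arbitrary boundary conditions and a slowly varying magnetic field of arbitrary sign. We prove that, in natural units, every scaling limit of the spin field solves the Ginzburg--Landau equation
\begin{equation*}
-\Delta\varphi-\lambda\varphi+\varphi^3=\mathsf h .
\end{equation*}
We deduce that the profile of the Dobrushin interface converges to the van der Waals profile $\tanh(z/\sqrt2)$ as $\beta\searrow\beta_c$. We also identify the scaling limit of the critical magnetisation in a convex domain with plus boundary conditions.

The proof builds on the incipient infinite cluster of random currents and on the localisation argument with which Panis obtained the exact asymptotics of the susceptibility. We show that his avoidance probability for two neighbouring incipient infinite clusters relates the energy density to the squared magnetisation in \emph{every} near-critical state.
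\end{abstract}

\section{Introduction}

The square-gradient theory of van der Waals \cite{vdW}, later developed by Ginzburg and Landau and by Cahn and Hilliard \cite{CH}, describes a system near its critical point by a smooth order parameter $\varphi$ which is a critical point of
\begin{equation}\label{eq:functional}
\int\Big(\frac12|\nabla\varphi|^2-\frac\lambda2\varphi^2+\frac14\varphi^4-\mathsf h\varphi\Big)\mathrm dx .
\end{equation}
Its best known prediction is that two coexisting phases are separated by a diffuse interface shaped like a hyperbolic tangent. The theory neglects fluctuations, and the criterion of Ginzburg \cite{Gin} predicts that this is legitimate for a short-range model when $d>4$. Rigorous derivations are available for Kac interactions, whose range is sent to infinity, see \cite{LP,Pre}. To the best of our knowledge, none has been given for the nearest-neighbour Ising model in any dimension.

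Much is known about orders of magnitude in this model when $d>4$. The exponents of the susceptibility and of the magnetisation were computed in \cite{Aiz,AF,ABF}. Near-critical bounds on the two-point function were obtained by Duminil-Copin and Panis \cite{DP}, and extended to positive fields in \cite{Pan26}. Van Engelenburg, Garban, Panis, and Severo \cite{EGPS} showed that plus boundary conditions at distance $n$ induce a critical magnetisation of order $1/n$. Very recently, Jiang and Lang \cite{JL} proved that the Dobrushin states \cite{Dob} break translation invariance for every $\beta>\beta_c$ when $d\geq4$. Estimates which hold up to multiplicative constants do not, however, identify an equation or a profile.

An exact constant was computed by Panis \cite{Pan24}. Using the mixing property of random currents of Aizenman and Duminil-Copin \cite{AD}, he constructed the \emph{incipient infinite cluster} (IIC) of the random current. He then showed that the event that two neighbouring clusters avoid each other is essentially local. This expresses the amplitude of the susceptibility as $\beta\nearrow\beta_c$ through an avoidance probability for two IICs.

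The goal of this paper is to derive the Ginzburg--Landau equation from this idea. We carry it over to inhomogeneous states, to fields and boundary conditions which change sign, and to $\beta>\beta_c$. Our proofs use neither the lace expansion nor a small parameter, and they cover all dimensions $d>4$.

\subsection{Definition of the model}

Let $|\cdot|$ be the $\ell^\infty$ norm on $\R^d$ and $\Lambda_n:=[-n,n]^d\cap\Z^d$. For $V\subset\Z^d$, let $E(V)$ be the set of nearest-neighbour edges of $V$, and $\partial V$ the set of vertices of $V$ with a neighbour outside $V$. For $V$ finite, couplings $J\in[0,\infty)^{E(V)}$ and a field $h\in\R^V$, the Ising measure is
\begin{equation}
\la F\ra_{V,J,h}:=\frac1{\mathbf Z_{V,J,h}}\sum_{\sigma\in\{\pm1\}^V}F(\sigma)\exp\Big(\sum_{xy\in E(V)}J_{xy}\sigma_x\sigma_y+\sum_{x\in V}h_x\sigma_x\Big).
\end{equation}
We write $m_{V,J,h}(x):=\la\sigma_x\ra_{V,J,h}$ and $G_{V,J}(x,y):=\la\sigma_x\sigma_y\ra_{V,J,0}$, both equal to $0$ if an argument is not in $V$. Covariances are denoted by $\la\cdot\,;\cdot\ra$. When $J\equiv\beta$, a boundary condition $\tau\in\{-1,0,1\}^{\Z^d}$ amounts to adding $\beta\sum_{y\notin V,\,y\sim x}\tau_y$ to $h_x$, which changes $h$ on $\partial V$ only. We indicate it by a superscript. We omit $h$ when $h=0$, and $V$ in the limit $V\nearrow\Z^d$. A \emph{Gibbs measure on} a possibly infinite set $V$ is a probability measure on $\{\pm1\}^V$ whose conditional law in each finite subset of $V\setminus\partial V$, given the other spins, is the Ising measure with that boundary condition.

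Let $\beta_c:=\inf\{\beta:\la\sigma_0\ra^+_\beta>0\}$. For small $t>0$, our units are the susceptibility, the second-moment correlation length, and the spontaneous magnetisation at distance $t$ from $\beta_c$:
\begin{equation}
\chi_t:=\sum_xG_{\beta_c-t}(0,x),\qquad \xi_t^2:=\frac1{2\chi_t}\sum_xx_1^2\,G_{\beta_c-t}(0,x),\qquad m_t:=\la\sigma_0\ra^+_{\beta_c+t}.
\end{equation}
When $d>4$, it is known that $\chi_t$, $\xi_t$, $m_t$ are of order $t^{-1}$, $t^{-1/2}$, $t^{1/2}$. We neither need nor prove that $t^{1/2}\xi_t$ and $t^{-1/2}m_t$ converge.

\subsection{The Ginzburg--Landau equation}

For an open set $\Omega\subset\R^d$, let $\Omega_t:=(\xi_t\Omega)\cap\Z^d$. Define the rescaled spin field by
\begin{equation}
\Phi_t(x):=\sigma_{\lfloor\xi_tx\rfloor}/m_t .
\end{equation}

\begin{Thm}\label{thm:GL}
Let $d>4$ and $\lambda\in\R$. Let $\Omega\subset\R^d$ be open and $\mathsf h:\Omega\to\R$ be continuous. For each $t$, consider any Gibbs measure on $\Omega_t$ with
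\begin{equation}
\beta=\beta_c+\lambda t,\qquad h_x=\frac{m_t}{\chi_t}\,\mathsf h(x/\xi_t).
\end{equation}
Along any sequence $t\to0$, the laws of $\Phi_t$ are tight in $H^{-d}_{\rm loc}(\Omega)$. Every limit in law is almost surely a locally bounded weak solution of
\begin{equation}\label{eq:GL}
-\Delta\varphi-\lambda\varphi+\varphi^3=\mathsf h\qquad\text{in }\Omega.
\end{equation}
\end{Thm}

Equation \eqref{eq:GL} contains no adjustable constant. Since the boundary conditions are arbitrary, the theorem cannot say which solution is selected. We now describe two situations in which we can identify it.

\subsection{The interface profile and plus boundary conditions}

Let $\la\cdot\ra^\pm_{\Lambda_N,\beta}$ be the measure with the Dobrushin boundary condition $\tau_x=\mathrm{sgn}(x_d)$, where $\mathrm{sgn}(0)=0$. As recalled in Section \ref{sec:appl}, the limit $m^\pm_\beta(x_d):=\lim_{N\to\infty}\la\sigma_x\ra^\pm_{\Lambda_N,\beta}$ exists and depends only on $x_d$.

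\begin{Thm}[van der Waals profile]\label{thm:vdW}
Let $d>4$. Then,
\begin{equation}
\lim_{t\searrow0}\ \sup_{z\in\Z}\bigg|\frac{m^\pm_{\beta_c+t}(z)}{m_t}-\tanh\Big(\frac z{\sqrt2\,\xi_t}\Big)\bigg|=0.
\end{equation}
\end{Thm}

The next result sharpens the estimate of \cite{EGPS} into a scaling limit. It confirms the mean-field form of the critical adsorption picture of Fisher and de Gennes \cite{FdG}. Its planar counterpart is due to Chelkak, Hongler, and Izyurov \cite{CHI}.

\begin{Thm}\label{thm:plus}
Let $d>4$ and let $\Omega$ be open, bounded and convex. For every $x\in\Omega$,
\begin{equation}
\lim_{t\searrow0}\frac1{m_t}\la\sigma_{\lfloor\xi_tx\rfloor}\ra^+_{\Omega_t,\beta_c}=u_\Omega(x),
\end{equation}
where $u_\Omega$ is the unique solution of $\Delta u=u^3$ in $\Omega$ which tends to $+\infty$ at the boundary.
\end{Thm}

\subsection{The energy density and the incipient infinite cluster}

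Let $\bP^{0\infty,\e_1\infty}$ be the IIC measure of \cite{Pan24} for two independent currents with respective sources $0$ and $\e_1$, see Section \ref{sec:iic}. Set
\begin{equation}
\mathsf p:=\bP^{0\infty,\e_1\infty}[\bC_{\n_1+\n_2}(0)\cap\bC_{\n_1+\n_2}(\e_1)=\emptyset],\qquad\kappa:=2d\,\mathsf p .
\end{equation}
By \cite[Theorems 1.3 and 1.4]{Pan24}, one has $\mathsf p>0$ and
\begin{equation}\label{eq:chi}
\lim_{t\searrow0}\kappa\,t\,\chi_t=1.
\end{equation}
Let $\varepsilon_0=\varepsilon_0(d)\in(0,1)$ be given by Lemma \ref{lem:apriori} below. We call a pair $(J,h)$ on $\Lambda_n$ \emph{$A$-admissible} if
\begin{equation}
\beta_c-An^{-2}\leq J\leq\beta_c+\varepsilon_0n^{-2},\qquad|h_x|\leq An^{-3}\quad\text{for }x\notin\partial\Lambda_n .
\end{equation}
Nothing is required on $\partial\Lambda_n$, so all boundary conditions are allowed.

\begin{Thm}\label{thm:energy}
Let $d>4$ and $A\geq1$. As $n\to\infty$, uniformly over $A$-admissible pairs $(J,h)$ and neighbours $x,y\in\Lambda_{n/2}$,
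\begin{equation}
\la\sigma_x\sigma_y\ra_{\Lambda_n,J,h}=\la\sigma_x\sigma_y\ra_{\Lambda_n,J,0}+\mathsf p\,\la\sigma_x\ra_{\Lambda_n,J,h}^2+o(n^{-2}).
\end{equation}
\end{Thm}

Let us describe the strategy. The difference between the energies of two states is the weight of an event on which two neighbouring clusters avoid each other. We localise this event as in \cite{Pan24}. The mixing property is not available in our states, and we use it indirectly: it makes the IIC an \emph{extremal} Gibbs measure for currents. It is then enough to dominate the local law of a cluster by a multiple of the IIC.

Theorem \ref{thm:energy} says that the free energy approximately solves a Hamilton--Jacobi equation in the variables $(\beta,h)$. Such equations are classical for mean-field models \cite{BZ,Mou}, and a one-sided version underlies the extrapolation principle of \cite{AF}. The Hopf--Lax formula shows that lowering $\beta$ by $s$ is compensated by adding the field $\kappa s\,m(x)$. We use this to move to a subcritical model whose correlation length is small compared with the scale of the profile. There, an expansion to third order in the field gives \eqref{eq:GL}. The leading terms cancel because the same constant $\mathsf p$ appears in \eqref{eq:chi} and in Theorem \ref{thm:energy}.

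\subsection{Open problems}

Theorem \ref{thm:GL} identifies the critical points of \eqref{eq:functional}, but not the functional itself.
\begin{Question}
Show that $\Phi_t$ satisfies a large deviation principle at speed $m_t^2\xi_t^d/\chi_t$, with rate function given by \eqref{eq:functional} up to an additive constant.
\end{Question}
Our units should absorb the logarithmic corrections of the marginal dimension.
\begin{Question}
Do Theorems \ref{thm:GL}--\ref{thm:plus} hold as stated when $d=4$?
\end{Question}

\section{The random current representation}

From now on $d>4$. We set $g(x):=(1\vee|x|)^{2-d}$, and use repeatedly that $(g*g)(x)\leq C(1\vee|x|)^{4-d}$. The constants $c,C>0$ may change from line to line.

\subsection{Definition and main properties}

Consider a finite graph, possibly with parallel edges, with couplings $J\geq0$. A field $h\geq0$ is encoded by a ghost vertex $\fg$, joined to each $x$ by an edge of coupling $h_x$. A \emph{current} $\n$ assigns a non-negative integer to each edge. Its weight is $w(\n):=\prod_eJ_e^{\n_e}/\n_e!$, and its \emph{sources} $\partial\n$ are the vertices of odd total degree. We write $Z^S[F]:=\sum_{\partial\n=S}w(\n)F(\n)$ and $\bP^S:=Z^S[\cdot]/Z^S[1]$, so that $\la\sigma_S\ra=Z^S[1]/Z^\emptyset[1]$. The products are denoted by $Z^{S,T}$ and $\bP^{S,T}$, and $xy$ stands for $\{x\}\Delta\{y\}$. For a pair of currents, connections and clusters $\bC(x)$ refer to the edges where $\n_1+\n_2>0$.

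The \emph{switching lemma} \cite[Lemma 2.2]{ADS} states that, if the second current lives on a subgraph $H$,
\begin{equation}\label{eq:switch}
Z^{S,xy}[F(\n_1+\n_2)]=Z^{S\Delta xy,\emptyset}\big[F(\n_1+\n_2)\one\{x\leftrightarrow y\text{ in }H\}\big].
\end{equation}
If $D$ is a set of edges, $\eta$ is a current on $D$, and $H_D:=\sum_{xy\in D}J_{xy}\sigma_x\sigma_y$, then by definition
\begin{equation}\label{eq:cyl}
\la\sigma_S\ra\bP^S[\n_{|D}=\eta]=w(\eta)\la\sigma_S\sigma_{\partial\eta}e^{-H_D}\ra=w(\eta)\la e^{-H_D}\ra\la\sigma_S\sigma_{\partial\eta}\ra_{D^c},
\end{equation}
where $\la\cdot\ra_{D^c}$ is the measure with the edges of $D$ removed.

The \emph{backbone} \cite[Section 4]{ABF} of a current with sources $xy$ is explored from $x$. At each step one tests, in a prescribed order, the untested edges at the present vertex, and crosses the first odd one. Let $\gamma$ be a partial exploration from $x$ to $z$, and $\overline\gamma$ its set of tested edges. The weight, divided by $Z^\emptyset[1]$, of the currents compatible with $\gamma$ is $\rho(\gamma)\la\sigma_z\sigma_y\ra_{\overline\gamma^c}$, where
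\begin{equation}\label{eq:rho}
\rho(\gamma):=\bP^\emptyset[\n\text{ is even on }\overline\gamma]\prod_{e\in\gamma}\tanh J_e .
\end{equation}
By Griffiths' inequality, removing edges that $\gamma$ does not cross can only increase $\rho(\gamma)$. Distinguishing whether the backbone visits a set of vertices $T$ gives the Simon-type inequality
\begin{equation}\label{eq:simon}
0\leq\la\sigma_x\sigma_y\ra_V-\la\sigma_x\sigma_y\ra_{V\setminus T}\leq\sum_{z\in T}\la\sigma_x\sigma_z\ra_V\la\sigma_z\sigma_y\ra_V,
\end{equation}
in which $y=\fg$ is allowed.

The next inequalities are classical \cite{Leb,vB,MM}. We include a proof of the form that we need.

\begin{Lem}\label{lem:sq}
Let $(s_x,q_x)\in\{(\pm1,0),(0,\pm1)\}$ be finitely many spins. Assume that their a priori law is a product measure which is invariant under each sign change. Weight it by $\exp(\sum J_{xy}s_xs_y+\sum J'_{xy}q_xq_y+\sum h_xs_x+\sum h'_xq_x)$ with non-negative coefficients. Then $\la q_x;q_y\ra\geq0$, $\la q_x;s_y\ra\leq0$, and $\la q_x;s_ys_z\ra\leq0$.
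\end{Lem}
\begin{proof}
Given $T:=\{x:q_x\neq0\}$, the spins $q$ and $s$ are independent ferromagnetic Ising models on $T$ and $T^c$. By Griffiths' inequality, the ratio $\mathbf Z_{T\cup\{x\}}/\mathbf Z_T=\la2\cosh(h'_x+\sum_yJ'_{xy}q_y)\ra_T$ increases with $T$, and the same holds for $s$. Hence the law of $T$ satisfies the FKG lattice condition. The conditional correlations of $q$ increase with $T$ and those of $s$ decrease. The claims follow from the FKG and Griffiths inequalities.
\end{proof}

We will also use the inequality of Ding, Song, and Sun \cite[Theorem 1.1 and Corollary 1.3]{DSS}: for every field $h$, of arbitrary sign,
\begin{equation}\label{eq:DSS}
\la\sigma_x\ra^+_{V,\beta,h}-\la\sigma_x\ra^-_{V,\beta,h}\leq2\la\sigma_x\ra^+_{V,\beta},\qquad0\leq\la\sigma_x;\sigma_y\ra_{V,J,h}\leq G_{V,J}(x,y).
\end{equation}
The following bound complements it.

\begin{Lem}\label{lem:cov}
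For every field $h$ and every $0\leq J'\leq J$,
\begin{equation}
\la\sigma_x;\sigma_y\ra_{V,J,h}\geq G_{V,J'}(x,y)-\sum_zG_{V,J'}(x,z)G_{V,J'}(z,y)\,m_{V,J,|h|}(z)^2 .
\end{equation}
\end{Lem}
\begin{proof}
Take independent configurations $\sigma,\sigma'$ with fields $|h|$ and $h$, and apply Lemma \ref{lem:sq} to $s=(\sigma+\sigma')/2$ and $q=(\sigma-\sigma')/2$. This gives $\la\sigma_x;\sigma_y\ra_{h}\geq\la\sigma_x;\sigma_y\ra_{|h|}$, so we may assume $h\geq0$. By \eqref{eq:switch} and conditioning on $\bC(\fg)$, the covariance equals $\bE^{\emptyset,\emptyset}[G_{V\setminus\bC(\fg),J}(x,y)]$. Replace $J$ by $J'$ inside the expectation, apply \eqref{eq:simon}, and use $\bP^{\emptyset,\emptyset}[z\in\bC(\fg)]=m(z)^2$.
\end{proof}

\subsection{The incipient infinite cluster}\label{sec:iic}

An event is \emph{local} if it depends on finitely many edges of $\Z^d$. Convergence of measures on currents always means convergence on local events.

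\begin{Thm}[{\cite[Theorems 2.5 and 3.1, Propositions 3.3 and 4.9]{Pan24}}]\label{thm:IIC}
For $x\in\Z^d$, the limit $\bP^{x\infty}:=\lim_{|y|\to\infty}\bP^{xy}_{\beta_c}$ exists. With $\bP^{x\infty,\emptyset}:=\bP^{x\infty}\otimes\bP^\emptyset_{\beta_c}$, the following hold.
\begin{enumerate}
\item[$(i)$] $\chi_t^{-1}\sum_yG_{\beta_c-t}(x,y)\bP^{xy}_{\beta_c-t}\to\bP^{x\infty}$ as $t\searrow0$.
\item[$(ii)$] For every local event $E$ and $\varepsilon>0$, there is $N$ such that the covariance of $E$ and $F$ under $\bP^{xy,\emptyset}_{\beta_c}$ is at most $\varepsilon$ in absolute value, for all $y\notin\Lambda_N$ and all events $F$ depending on edges outside $\Lambda_N$.
\item[$(iii)$] Under $\bP^{x\infty,\emptyset}$, the cluster $\bC(x)$ is infinite and one-ended, and it contains $z$ with probability $G_{\beta_c}(x,z)=\lim_{|y|\to\infty}\bP^{xy,\emptyset}_{\beta_c}[x\leftrightarrow z]$.
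\item[$(iv)$] $\bP^{0y,\e_1y'}_{\beta_c}[\bC(0)\cap\bC(\e_1)=\emptyset]\to\mathsf p$ as $|y|\wedge|y'|\wedge|y-y'|\to\infty$.
\end{enumerate}
\end{Thm}

The Gibbs measure on $\Z^d$ at $(\beta_c,0)$ is unique \cite{ADS}. Therefore, whenever $(V,J,h)$ converges locally to $(\Z^d,\beta_c,0)$, the spin measures converge to $\la\cdot\ra_{\beta_c}$. By \eqref{eq:cyl}, the sourceless currents then converge to $\bP^\emptyset_{\beta_c}$.

\subsection{Near-critical estimates}

By the infrared bound \cite{FSS} and \cite[Theorem 1.4 and Remark 1.7]{DP},
\begin{equation}\label{eq:DP}
c\,g(x)\leq G_{\beta_c}(0,x)\leq Cg(x),\qquad G_{\beta_c-t}(0,x)\leq Cg(x)e^{-c\sqrt t|x|}.
\end{equation}
By the same remark, there is a set $U_t\ni0$ such that
\begin{equation}\label{eq:U}
\mathrm{diam}(U_t)\leq Ct^{-1/2},\qquad(\beta_c-t)\sum_{y\in U_t,\ z\notin U_t,\ y\sim z}G_{U_t,\beta_c-t}(0,y)<\tfrac12 .
\end{equation}
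Equations \eqref{eq:chi} and \eqref{eq:DP} give $\xi_t\asymp t^{-1/2}$, and $m_t\asymp t^{1/2}$ by \cite{AF,ABF}. Finally, \cite[Theorem 1.2]{EGPS} states that
\begin{equation}\label{eq:onearm}
c/r\leq\la\sigma_0\ra^+_{\Lambda_r,\beta_c}\leq C/r .
\end{equation}
Iterating the Simon--Lieb inequality \cite{Sim,Lie} inside $\Lambda_{r/2}$ with translates of $U_t$, and then using \eqref{eq:onearm}, we get
\begin{equation}\label{eq:screen}
\la\sigma_0\ra^+_{\Lambda_r,\beta_c-t}\leq Cr^{-1}e^{-cr\sqrt t}.
\end{equation}

\begin{Lem}\label{lem:apriori}
There exist $\varepsilon_0,C>0$, depending only on $d$, such that the following holds. If $J\leq\beta_c+\varepsilon_0n^{-2}$ on $\Lambda_n$, and $|h|\leq H$ off $\partial\Lambda_n$, then
\begin{align}
G_{\Lambda_n,J}(x,y)&\leq Cg(x-y),\label{eq:apG}\\
|m_{\Lambda_n,J,h}(x)|&\leq C(r^{-1}+r^2H)\qquad\text{for }1\leq r\leq\mathrm{dist}(x,\partial\Lambda_n).\label{eq:apm}
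\end{align}
\end{Lem}
\begin{proof}
Let $N(\beta):=\max_{x,y}G_{\Lambda_n,\beta}(x,y)/g(x-y)$. Lebowitz' inequality gives
\begin{equation}\label{eq:leb}
\partial_\beta G_{\Lambda_n,\beta}(x,y)\leq CN(\beta)^2(1\vee|x-y|)^{4-d}\leq Cn^2N(\beta)^2g(x-y).
\end{equation}
Since $N(\beta_c)\leq C$, integration gives \eqref{eq:apG} for $\varepsilon_0$ small.

By monotonicity, it suffices to prove \eqref{eq:apm} for $x=0$, $r=n$, $J\equiv\beta_c+\varepsilon_0n^{-2}$, $h\equiv H$, and plus spins on $\partial\Lambda_n$. Let $r_x:=1+\mathrm{dist}(x,\partial\Lambda_n)$ and $N':=\max_xr_xm(x)$. Fix $x$ with $r_x\geq8$, and lower the parameters linearly to $(\beta_c,0)$ inside $x+\Lambda_{r_x/2}$. At the end, the magnetisation at $x$ is at most $C/r_x$ by \eqref{eq:onearm}. Along the way we use the GHS inequality
$\la\sigma_x;\sigma_y\sigma_z\ra\leq\la\sigma_x;\sigma_y\ra m(z)+\la\sigma_x;\sigma_z\ra m(y)$,
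together with \eqref{eq:DSS} and \eqref{eq:apG}. This yields
\begin{equation*}
m(x)\leq C/r_x+Cr_x^2\big(H+\varepsilon_0n^{-2}N'/r_x\big).
\end{equation*}
Hence $N'\leq C+Cn^3H+C\varepsilon_0N'$, which concludes the proof for $\varepsilon_0$ small.
\end{proof}

\section{The energy density: proof of Theorem \ref{thm:energy}}

\subsection{Extremality of the IIC}

Call a finite measure on pairs of currents on $\Z^d$ with sources $(\{x\},\emptyset)$ \emph{Gibbsian} if, for every $k$, given the currents outside $E(\Lambda_k)$, the currents on $E(\Lambda_k)$ are distributed according to the critical weights $w(\n_1)w(\n_2)$ subject to the source constraints. This property passes to limits, and $\bP^{x\infty,\emptyset}$ is Gibbsian.

Under $\bP^{x\infty,\emptyset}$, almost surely,
\begin{equation}\label{eq:oneend}
\text{for every $k$, there is exactly one infinite cluster once $E(\Lambda_k)$ is removed.}
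\end{equation}
Indeed, adding $2$ to $\n_1$ on all edges of a large box is an absolutely continuous modification. If \eqref{eq:oneend} failed, it would give $\bC(x)$ two ends, against Theorem \ref{thm:IIC}$(iii)$.

\begin{Lem}\label{lem:extremal}
Let $\mathcal M$ be Gibbsian. Assume that the image of $\mathcal M$ under $(\n_1,\n_2)\mapsto\n_1+\n_2$ is at most $C$ times that of $\bP^{x\infty,\emptyset}$. Then $\mathcal M$ is a multiple of $\bP^{x\infty,\emptyset}$.
\end{Lem}
\begin{proof}
View $\n_1+\n_2$ as a multigraph $\mathcal N$, and $\n_1$ as a subgraph of it, by choosing uniformly which parallel edges belong to $\n_1$. For a Gibbsian measure, the law of this subgraph given $\mathcal N$ is invariant under symmetric difference with any finite even subgraph of $\mathcal N$.

Under \eqref{eq:oneend}, finite even subgraphs are dense in the compact group of all even subgraphs. To see this, keep the part of an even subgraph which lies in $E(\Lambda_k)$ or in the finite clusters of $\mathcal N\setminus E(\Lambda_k)$ meeting $\Lambda_k$. Its odd vertices lie in the unique infinite cluster of $\mathcal N\setminus E(\Lambda_k)$, where they can be paired by finite paths. The law of $\n_1$ given $\mathcal N$ is therefore a translate of the Haar measure, and it is the same under both measures. Hence $\mathcal M\leq C\bP^{x\infty,\emptyset}$.

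The density of one Gibbs measure with respect to another is tail measurable \cite[Theorem 7.7]{Geo}. Letting $|y|\to\infty$ in Theorem \ref{thm:IIC}$(ii)$ shows that $\bP^{x\infty,\emptyset}$ is tail trivial. The density is thus constant.
\end{proof}

For $T\subset\Z^d$ finite, let $\mathcal Z_T$ be the event that the current vanishes on all edges meeting $T$. Define
\begin{equation}\label{eq:esc}
\Esc_T(x):=\frac{\bP^{x\infty}[\mathcal Z_T]}{\bP^\emptyset_{\beta_c}[\mathcal Z_T]}=\lim_{|y|\to\infty}\frac{G_{\Z^d\setminus T,\beta_c}(x,y)}{G_{\beta_c}(x,y)},\qquad\pi(x):=\lim_{k\to\infty}\bE^{0\infty,\emptyset}\big[\Esc_{\bC(0)\cap\Lambda_k}(x)\big].
\end{equation}
The second equality follows from \eqref{eq:cyl}, and the last limit is monotone.

\begin{Lem}\label{lem:pi}
One has $\pi(\e_1)=\mathsf p$, and $\pi(x)\to1$ as $|x|\to\infty$.
\end{Lem}
\begin{proof}
Write $G=G_{\beta_c}$. By \eqref{eq:simon} and \eqref{eq:DP}, $0\leq1-\Esc_T(x)\leq C\sum_{z\in T}g(x-z)$. Theorem \ref{thm:IIC}$(iii)$ then gives $0\leq1-\pi(x)\leq C(g*g)(x)$. Next, conditioning on $\bC(0)$,
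\begin{equation*}
\bP^{0y,\e_1y'}_{\beta_c}[\bC(0)\cap\bC(\e_1)=\emptyset]=\bE^{0y,\emptyset}_{\beta_c}\big[G_{\Z^d\setminus\bC(0),\beta_c}(\e_1,y')\big]/G(\e_1,y').
\end{equation*}
Take $y'=-y$ with $|y|\geq2k$. By \eqref{eq:simon}, replacing $\bC(0)$ by $\bC(0)\cap\Lambda_k$ on the right costs at most
\begin{equation*}
\sum_{z\notin\Lambda_k}\frac{G(0,z)G(z,y)}{G(0,y)}\,\frac{G(\e_1,z)G(z,y')}{G(\e_1,y')}\leq Ck^{4-d},
\end{equation*}
see \cite[Proposition A.1]{Pan24}. The probabilities of the events $\{0\leftrightarrow z\}$ converge by Theorem \ref{thm:IIC}$(iii)$, and these events are increasing unions of local events. So $\bC(0)\cap\Lambda_k$ converges in law as $|y|\to\infty$. We conclude with Theorem \ref{thm:IIC}$(iv)$ by letting $|y|\to\infty$ and then $k\to\infty$.
\end{proof}

\subsection{Local limit of one cluster}

In the rest of this section, we fix a sequence $n\to\infty$ of $A$-admissible pairs and of points of $\Lambda_{n/2}$. We translate the picture so that the marked point is the origin, and call $\Lambda$ the translated box. Constants may depend on $A$. By \eqref{eq:apm}, all magnetisations are at most $C/n$ on $\Lambda_{n/4}$.

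\begin{Prop}\label{prop:one}
Assume $h\geq0$. Let $V=V(n)\subset\Lambda$ eventually contain every fixed box. Write $m_V=m_{V,J,h}$, and assume that $n\,m_V(0)\to\alpha$. Then, for every $x\in\Z^d$ and every finite $T\subset\Z^d$,
\begin{equation}\label{eq:one}
n\,m_V(x)\,\bP^{x\fg}_V\to\alpha\,\bP^{x\infty},\qquad n\,m_{V\setminus T}(x)\to\alpha\,\Esc_T(x).
\end{equation}
\end{Prop}
Since the sequence is arbitrary, the errors in \eqref{eq:one}, with $\alpha$ replaced by $n\,m_V(0)$, are uniform over all $V\supset\Lambda_R$ as soon as $R=R(n)\to\infty$.

\begin{proof}
The measures $n\,m_V(x)\bP_V^{x\fg}$ have bounded mass. They are tight, since given its parities a current consists of independent conditioned Poisson variables. They give mass at most $nh_z\to0$ to the event that a fixed ghost edge $z\fg$ is used. So, if $\mathcal M_x$ is a subsequential limit, $\mathcal M_x\otimes\bP^\emptyset_{\beta_c}$ is Gibbsian. We check the hypothesis of Lemma \ref{lem:extremal}.

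Fix $M\geq A$ and let $\beta_0:=\beta_c-Mn^{-2}$. Split each edge $e$ of $V\cap\Lambda_{n/4}$ into a \emph{weak} edge of coupling $\beta_0$ and an \emph{extra} edge of coupling $J^{\rm ex}_e:=J_e-\beta_0$. The ghost edges at $\Lambda_{n/4}$ are also called extra. With the convention $m_V(\fg)=1$, every extra edge satisfies
\begin{equation}\label{eq:extra}
J^{\rm ex}_{yz}\,m_V(z)\leq CMn^{-3}\qquad(y\neq\fg).
\end{equation}
Let $\n_1\sim\bP^{x\fg}_V$, and let $\n_2$ be an independent sourceless current on the graph $H$ of weak edges. Let $\mathcal G$ be the event that $x$ is connected, by weak edges with $\n_1>0$, to an endpoint of an extra edge with $\n_1>0$.

\paragraph{Bound on $\mathcal G^c$.} Let $U:=x+U_{Mn^{-2}}$. Explore the backbone of $\n_1$ until it leaves $U$, testing weak edges only, and testing first at each vertex those which leave $U$. On $\mathcal G^c$, this exploration cannot get stuck. If it leaves through $yz$, it does so at its first visit to $y$. By the monotonicity of \eqref{eq:rho}, the sum of $\rho(\gamma)$ over such explorations is at most $\beta_0G_{U,\beta_0}(x,y)$. By \eqref{eq:U}, the sum over all exits is at most $1/2$. We restart from $z$, with the tested edges removed and with $U$ centred at $z$. For $M$ large, this can be done $c\sqrt M$ times inside $\Lambda_{n/5}$. The remaining current has weight at most $C/n$, so that
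\begin{equation}\label{eq:bad}
n\,m_V(x)\bP^{x\fg}_V[\mathcal G^c]\leq C2^{-c\sqrt M}.
\end{equation}

\paragraph{Bound on $\mathcal G$.} Let $E$ be the event that $\n_1+\n_2$ takes prescribed values on a finite set $D$ of edges of $\Z^d$. Take a union bound over the extra edge $yz$ in the definition of $\mathcal G$, remove one unit of $\n_1$ from it, and switch the sources $xy$ to $\n_2$ by \eqref{eq:switch}. By \eqref{eq:extra}, the terms with $|y|\leq\sqrt n$ contribute $O(n^{-2})$. Hence
\begin{equation}\label{eq:good}
m_V(x)\,\bP_V^{x\fg}\otimes\bP_H^\emptyset[E\cap\mathcal G]\leq\sum_{yz:\,|y|>\sqrt n}J^{\rm ex}_{yz}\,m_V(z)\,G_{H}(x,y)\,\bP_V^{z\fg}\otimes\bP_H^{xy}[E]+o(n^{-1}).
\end{equation}
For a local function $F$ and $z\neq\fg$ as in the sum, the FKG inequality, \eqref{eq:DSS} and \eqref{eq:apG} give $|\la\sigma_z;F\ra|\leq C_F\,g(z)=o(n^{-1})$. By the first identity in \eqref{eq:cyl},
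\begin{equation*}
m_V(z)\bP_V^{z\fg}[\n_{|D}=\eta]=m_V(z)\bP^\emptyset_{\beta_c}[\n_{|D}=\eta]+o(n^{-1}).
\end{equation*}
For $z=\fg$, the first current is sourceless and converges to $\bP^\emptyset_{\beta_c}$. By the second identity in \eqref{eq:cyl} and Griffiths' inequality, uniformly in $y$,
\begin{equation*}
G_H(x,y)\bP_H^{xy}[\n_{|D}=\eta]\leq(1+o(1))\,G_{\beta_0}(x,y)\bP^{xy}_{\beta_0}[\n_{|D}=\eta].
\end{equation*}
Now use \eqref{eq:extra}, Theorem \ref{thm:IIC}$(i)$, and $\chi_{Mn^{-2}}\leq Cn^2/M$. The right-hand side of \eqref{eq:good} is at most $Cn^{-1}\bP^{x\infty,\emptyset}[E]+o(n^{-1})$, with $C$ independent of $M$. Adding \eqref{eq:bad} and letting $n\to\infty$ and then $M\to\infty$, we obtain $\mathcal M_x\otimes\bP^\emptyset_{\beta_c}[E]\leq C\bP^{x\infty,\emptyset}[E]$. By Lemma \ref{lem:extremal}, $\mathcal M_x=\alpha_x\bP^{x\infty}$ for some $\alpha_x\geq0$.

\paragraph{Conclusion.} Extract the limits along the same subsequence for all $x$. For $x\sim x'$,
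\begin{equation*}
m_V(x)\bP_V^{x\fg}[\n_{xx'}=1]=J_{xx'}m_V(x')\bP_V^{x'\fg}[\n_{xx'}=0].
\end{equation*}
Let $a_j:=\bP^{x\infty}[\n_{xx'}=j]$. By lattice symmetry, $\alpha_xa_1=\beta_c\alpha_{x'}a_0$ and $\alpha_{x'}a_1=\beta_c\alpha_xa_0$. Since $a_0+a_1>0$, subtracting gives $\alpha_x=\alpha_{x'}$, and so $\alpha_x=\alpha$ for all $x$. The second limit in \eqref{eq:one} follows from $m_{V\setminus T}(x)=m_V(x)\bP_V^{x\fg}[\mathcal Z_T]/\bP_V^\emptyset[\mathcal Z_T]$.
\end{proof}

\subsection{Two clusters avoiding each other}

We first show that the field has a negligible effect on the covariance of distant spins.

\begin{Lem}\label{lem:far}
There is a function $\omega$, depending only on $d$ and $A$ and tending to $0$ at infinity, such that for all $x,y\in\Z^d$,
\begin{equation}
\limsup_{n\to\infty}\,n^2\big|\la\sigma_x;\sigma_y\ra_{\Lambda,J,h}-G_{\Lambda,J}(x,y)\big|\leq\omega(|x-y|).
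\end{equation}
\end{Lem}
\begin{proof}
By \eqref{eq:DSS}, we only need a lower bound on the covariance. Let $M\geq A$ and $\beta_0:=\beta_c-Mn^{-2}$. By \eqref{eq:leb}, $G_{\Lambda,J}(x,y)-G_{\Lambda,\beta_0}(x,y)\leq CMn^{-2}(1\vee|x-y|)^{4-d}$. Apply Lemma \ref{lem:cov} with $J'=\beta_0$. By \eqref{eq:apm}, $m(z)\leq C/(1\vee\mathrm{dist}(z,\partial\Lambda))$. In the sum over $z$, the points of $\Lambda_{n/4}$ contribute at most $Cn^{-2}(1\vee|x-y|)^{4-d}$. By \eqref{eq:DP}, the others contribute at most $Cn^{4-2d}e^{-c\sqrt M}n^{d-1}\leq Ce^{-c\sqrt M}n^{-2}$. Choose $M=A\vee|x-y|^{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{thm:energy}}]
We drop $\Lambda,J$ from the notation. It suffices to prove that, if $a,b\geq0$ are fields and $(J,a+b)$ is $A$-admissible,
\begin{equation}\label{eq:goal}
\la\sigma_0\sigma_{\e_1}\ra_{a+b}-\la\sigma_0\sigma_{\e_1}\ra_{a-b}=\mathsf p\big(m_{a+b}(0)^2-m_{a-b}(0)^2\big)+o(n^{-2}).
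\end{equation}
Indeed, one then applies \eqref{eq:goal} with $a=b=|h|/2$ and with $(a,b)=(h_+,h_-)$, and subtracts. We pass to subsequences freely.

\paragraph{Step 1: representation.} Attach two ghosts $\fa,\fb$ to $\Lambda$, with couplings $a$ and $b$, and treat them as ordinary vertices. Conditioning on $\sigma_\fa=1$ and $\sigma_\fb=\pm1$ gives $\la\cdot\ra_{a\pm b}$. With $\vartheta:=\la\sigma_\fa\sigma_\fb\ra$, this means that
\begin{equation*}
m_{a\pm b}(x)=\frac{\la\sigma_x\sigma_\fa\ra\pm\la\sigma_x\sigma_\fb\ra}{1\pm\vartheta},\qquad\la\sigma_x\sigma_y\ra_{a\pm b}=\frac{\la\sigma_x\sigma_y\ra\pm\la\sigma_x\sigma_y\sigma_\fa\sigma_\fb\ra}{1\pm\vartheta}.
\end{equation*}
Let $\bA,\bB$ be the clusters of $\fa,\fb$. Let $\mathcal D:=\{\bA\neq\bB\}$, so that $\bP^{\emptyset,\emptyset}[\mathcal D]=1-\vartheta^2$. Set $W^{S,T}[F]:=Z^{S,T}[F\one_{\mathcal D}]/Z^{\emptyset,\emptyset}[\one_{\mathcal D}]$ and
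\begin{equation*}
u(x):=W^{x\fa,\emptyset}[1],\qquad v(y):=W^{y\fb,\emptyset}[1],\qquad D(x,y):=W^{y\fb,x\fa}[1].
\end{equation*}
The switching lemma turns the above formulas into
\begin{equation}\label{eq:rep}
m_{a\pm b}=u\pm v,\qquad\la\sigma_x\sigma_y\ra_{a+b}-\la\sigma_x\sigma_y\ra_{a-b}=2D(x,y)+2D(y,x).
\end{equation}
Write $m^a_T:=m_{\Lambda\setminus T,J,a}$, and similarly $m^b_T$. Conditioning on $\bB$ gives
\begin{equation}\label{eq:condB}
D(x,y)=W^{y\fb,\emptyset}[m^a_\bB(x)],\quad u(x)=W^{\emptyset,\emptyset}[m^a_\bB(x)],\quad W^{\emptyset,\emptyset}[x\in\bA]=W^{\emptyset,\emptyset}[m_\bB^a(x)^2].
\end{equation}
Let $R:=\lfloor n^{1/d}\rfloor$. By the last identity and symmetry, $\bA\cup\bB$ meets $\Lambda_R$ with $W^{\emptyset,\emptyset}$-probability at most $CR^dn^{-2}\to0$. Proposition \ref{prop:one} then shows that the limits $\bar u:=\lim n\,u(x)$ and $\bar v:=\lim n\,v(x)$ do not depend on $x$.

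\paragraph{Step 2: local limit of $\bB$.} Fix $y$ and let $\mathcal W:=nW^{y\fb,\emptyset}$. Conditioning on $\bA$ gives, for any function $F$ of the currents off $\bA$,
\begin{equation*}
\mathcal W[F]=W^{\emptyset,\emptyset}\Big[n\,m^b_\bA(y)\,\bE^{y\fb,\emptyset}_{\Lambda\setminus\bA}[F]\Big].
\end{equation*}
Thus $\mathcal W[\bA\cap\Lambda_R\neq\emptyset]\to0$, and $\mathcal W\to\bar v\,\bP^{y\infty,\emptyset}$ by Proposition \ref{prop:one}. By switching,
\begin{equation}\label{eq:zinB}
\mathcal W[z\in\bB]=W^{\emptyset,\emptyset}\big[n\,m^b_\bA(z)\la\sigma_y\sigma_z\ra_{\Lambda\setminus\bA,J,b}\big]\longrightarrow\bar v\,G_{\beta_c}(y,z)=\bar v\,\bP^{y\infty,\emptyset}[y\leftrightarrow z].
\end{equation}
As $y\in\bB$, it follows that for each $z$,
\begin{equation}\label{eq:localconn}
\lim_{r\to\infty}\limsup_{n\to\infty}\mathcal W[z\in\bB,\ z\text{ is not connected to }y\text{ inside }\Lambda_r]=0.
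\end{equation}

\paragraph{Step 3: localisation.} By \eqref{eq:DSS} and Lemma \ref{lem:apriori}, for $z,z'\in\Lambda_R$ one has $\la\sigma_z\sigma_{z'}\ra_{a+b}\leq Cg(z-z')+Cn^{-2}\leq Cg(z-z')$. In particular, the identity in \eqref{eq:zinB} gives $\mathcal W[z\in\bB]\leq Cg(y-z)$ on $\Lambda_R$. Let $\bB_k:=\bB\setminus(\Lambda_R\setminus\Lambda_k)$. By \eqref{eq:simon},
\begin{equation*}
0\leq\mathcal W\big[n\,m^a_{\bB_k}(x)-n\,m^a_\bB(x)\big]\leq C\sum_{z\notin\Lambda_k}g(x-z)g(y-z).
\end{equation*}
Introduce $X:=n\,m^a_{\bB\setminus\Lambda_R}(0)\in[0,C]$. Proposition \ref{prop:one}, applied to $V=\Lambda\setminus(\bB\setminus\Lambda_R)$, gives $n\,m^a_{\bB_k}(x)=X\,\Esc_{\bB\cap\Lambda_k}(x)+o(1)$ uniformly in $\bB$. By \eqref{eq:condB}, and since $d>4$,
\begin{equation}\label{eq:loc}
\lim_{k\to\infty}\limsup_{n\to\infty}\Big|n^2D(x,y)-\mathcal W\big[X\,\Esc_{\bB\cap\Lambda_k}(x)\big]\Big|=0.
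\end{equation}

\paragraph{Step 4: $X$ decouples.} We claim that any limit of the weighted measures $X\mathcal W$ is Gibbsian. Fix $k\geq|y|$, and let $\bB'$ be the cluster of $\fb$ once $E(\Lambda_k)$ is removed. Suppose that $\bB\setminus\Lambda_R\neq\bB'\setminus\Lambda_R$, and that no ghost edge is used in $\Lambda_r$, where $k<r<R$. Then two distinct clusters of $E(\Lambda_r)\setminus E(\Lambda_k)$ join $\Lambda_k$ to $\partial\Lambda_r$: one inside $\bB'$, and one inside $\bB\setminus\bB'$. This is a local event. By \eqref{eq:oneend}, its $\bP^{y\infty,\emptyset}$-probability tends to $0$ as $r\to\infty$. By Step 2, we may therefore replace $\bB$ by $\bB'$ in the definition of $X$, at a cost $o(1)$.

After this replacement, $X$ depends only on edges outside $E(\Lambda_k)$. So does the event $\mathcal D\cap\{\bA\cap\Lambda_k=\emptyset\}$, which carries all the mass of $\mathcal W$ up to $o(1)$. Since $J\to\beta_c$, the claim follows.

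As $X\leq C$, Lemma \ref{lem:extremal} gives $X\mathcal W\to c_y\bP^{y\infty,\emptyset}$ for some $c_y\in[0,C]$. With \eqref{eq:localconn} and \eqref{eq:loc}, we obtain for all $x\neq y$,
\begin{equation}\label{eq:Dlim}
n^2D(x,y)\longrightarrow c_y\,\pi(x-y).
\end{equation}

\paragraph{Step 5: identification of $c_y$.} By \eqref{eq:rep},
\begin{equation*}
\tfrac12\big(\la\sigma_x;\sigma_y\ra_{a+b}-\la\sigma_x;\sigma_y\ra_{a-b}\big)=D(x,y)+D(y,x)-u(x)v(y)-u(y)v(x).
\end{equation*}
Lemma \ref{lem:far} and \eqref{eq:Dlim} give $|(c_x+c_y)\pi(x-y)-2\bar u\bar v|\leq\omega(|x-y|)$. By Lemma \ref{lem:pi}, $c_x+c_y\to2\bar u\bar v$ as $|x-y|\to\infty$, uniformly. Write $2c_y=(c_x+c_y)+(c_z+c_y)-(c_x+c_z)$, and let $x=-z$ tend to infinity. This shows that $c_y=\bar u\bar v$ for every $y$. By \eqref{eq:rep}, \eqref{eq:Dlim} and Lemma \ref{lem:pi}, both sides of \eqref{eq:goal} equal $4\mathsf p\bar u\bar v\,n^{-2}+o(n^{-2})$.
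\end{proof}

\section{The Ginzburg--Landau equation: proof of Theorem \ref{thm:GL}}

\subsection{Trading temperature for a magnetic field}

\begin{Prop}\label{prop:trade}
Fix $A\geq1$. Let $(\beta,h)$ be $A$-admissible on $\Lambda_n$, with magnetisation $m$, and let $0<S\leq An^{-2}$. Set $B:=\Lambda_{n/2}$. Let $\tilde m$ be the magnetisation for the couplings $\beta-S\one_{E(B)}$ and the field $h+\kappa S\,m\one_B$. Then, uniformly as $n\to\infty$,
\begin{equation}
\sum_{x\in B}(\tilde m(x)-m(x))^2=o(n^{d-2}).
\end{equation}
\end{Prop}
\begin{proof}
Let $J_s:=\beta-s\one_{E(B)}$. For $f\in\R^B$, set $F(s,f):=\log\mathbf Z_{\Lambda_n,J_s,h+f}-\log\mathbf Z_{\Lambda_n,J_s,0}$. This function is convex in $f$, and $\nabla F$ is the magnetisation on $B$. By \eqref{eq:DSS} and \eqref{eq:apG}, its Hessian in $f$ has norm at most $Cn^2$. Summing Theorem \ref{thm:energy} over $E(B)$ gives
\begin{equation}\label{eq:HJ}
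\partial_sF+\frac\kappa2\|\nabla F\|_2^2=o(n^{d-2}),
\end{equation}
uniformly over $s\leq S$ and $\|f\|_\infty\leq A'n^{-3}$, for any fixed $A'$. For $0<s\leq S$ and $\|f\|_\infty\leq n^{-3}$, define
\begin{equation*}
\Psi(s,f):=\max_{k\in\R^B}\Big[F(s,f+k)-\frac{\|k\|_2^2}{2\kappa s}\Big].
\end{equation*}
A maximiser satisfies $k=\kappa s\nabla F(s,f+k)$. By \eqref{eq:apm} with $r=\eta n$,
\begin{equation*}
\|k\|_\infty\leq CAn^{-2}\Big((\eta n)^{-1}+\eta^2n^2\big(2An^{-3}+\|k\|_\infty\big)\Big).
\end{equation*}
Choosing $\eta=\eta(A)$ small gives $\|k\|_\infty\leq C_An^{-3}$, so \eqref{eq:HJ} applies at $f+k$. The map $s\mapsto\Psi(s,f)$ is locally Lipschitz and tends to $F(0,f)$ as $s\to0$. Where it is differentiable, its derivative is $\partial_sF(s,f+k)+\|k\|_2^2/(2\kappa s^2)$, which is the left-hand side of \eqref{eq:HJ}. Therefore, uniformly in $f$,
\begin{equation}\label{eq:HL}
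\Psi(S,f)=F(0,f)+o(n^{d-4}).
\end{equation}
Let $k=\kappa S\psi$ be a maximiser for $\Psi(S,0)$, so that $\psi=\nabla F(S,\kappa S\psi)$ and $\|\psi\|_\infty\leq C_A/n$. By convexity and the Hessian bound,
\begin{equation*}
\Psi(S,f)\geq\Psi(S,0)+f\cdot\psi,\qquad F(0,f)\leq F(0,0)+f\cdot m+Cn^2\|f\|_2^2 .
\end{equation*}
With \eqref{eq:HL}, this gives $f\cdot(\psi-m)\leq Cn^2\|f\|_2^2+o(n^{d-4})$. Taking $f=\eta'n^{-2}(\psi-m)$ with $\eta'$ a small constant, we get $\|\psi-m\|_2^2=o(n^{d-2})$. Finally, $\tilde m=\nabla F(S,\kappa Sm)$, so the Hessian bound gives $\|\tilde m-\psi\|_2\leq CA\|m-\psi\|_2$.
\end{proof}

\subsection{The equation in a small box}

The following subcritical expansion is proved in Appendix \ref{app}. By \eqref{eq:DSS}, for $\beta<\beta_c$ and any field $f$ there is a unique Gibbs measure on $\Z^d$.

\begin{Lem}\label{lem:expansion}
Let $s\in(0,\beta_c)$, $G=G_{\beta_c-s}$ and $\chi=\chi_s$. There is $\gamma_s\in[0,C]$ such that, whenever $\|f\|_\infty\leq H$,
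\begin{equation*}
\big|m_{\beta_c-s,f}(x)-(G*f)(x)+\gamma_s\chi^4f_x^3\big|\leq C\chi^7H^5+\chi^2H^2\sum_y(G*G)(x,y)\,|f_y-f_x|,
\end{equation*}
where $C$ depends only on $d$.
\end{Lem}

Write $\ell:=t^{-1/2}$. From any sequence $t\to0$, extract a subsequence along which the limits
\begin{equation}\label{eq:subseq}
\bar m:=\lim\ell\,m_t\in(0,\infty),\qquad K^{(\mu)}:=\lim\kappa\mu t\,\xi_{\mu t}^2,\qquad\gamma^{(\mu)}:=\lim\gamma_{\mu t}
\end{equation}
exist for all integers $\mu\geq1$. Let $(K,\gamma)$ be a limit point of the bounded sequence $(K^{(\mu)},\gamma^{(\mu)})_{\mu\geq1}$. We work along this subsequence, and set $Q_r:=(-r,r)^d$.

\begin{Prop}\label{prop:box}
Let $\lambda\delta^2\leq\varepsilon_0$, $n:=\lfloor\delta\ell\rfloor$ and $\beta:=\beta_c+\lambda t$. Let $h=h(t)$ be a field on $\Lambda_n$ which is $O(\ell^{-3})$ off $\partial\Lambda_n$. Assume that $\ell^3h_{\lfloor\ell x\rfloor}\to\mathsf h(x)$ uniformly on $Q_{\delta/2}$. Then the functions $\phi_t(x):=\ell\,m_{\Lambda_n,\beta,h}(\lfloor\ell x\rfloor)$ are uniformly bounded on $Q_{\delta/2}$ and relatively compact in $L^2(Q_{\delta/4})$. Their limit points are weak solutions of
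\begin{equation}\label{eq:GLraw}
-K\Delta\phi-\kappa\lambda\phi+\gamma\phi^3=\mathsf h .
\end{equation}
\end{Prop}
\begin{proof}
Boundedness follows from \eqref{eq:apm}. We set $\phi_t$ and $\mathsf h$ to $0$ outside $Q_{\delta/2}$. Fix a large integer $\mu$. Below, constants do not depend on $\mu$, and $o(1)$ refers to $t\to0$ at fixed $\mu$.

Apply Proposition \ref{prop:trade} with $S=(\mu+\lambda)t$. In $B$, the new model has inverse temperature $\beta_c-\mu t$ and field $f:=(h+\kappa Sm)\one_B$, with $\|f\|_\infty\leq C\mu\ell^{-3}$. By \eqref{eq:DSS} and \eqref{eq:screen}, on $\Lambda_{n/3}$ one has $|\tilde m-m_{\beta_c-\mu t,f}|\leq C\ell^{-1}e^{-c\sqrt\mu}$.

Let $w_t(x):=\ell\chi_{\mu t}f_{\lfloor\ell x\rfloor}$. It is bounded and, by \eqref{eq:chi},
\begin{equation}\label{eq:w}
w_t=\phi_t+\frac{\kappa\lambda\phi_t+\mathsf h}{\kappa\mu}+o(1)\qquad\text{in }L^2(\R^d).
\end{equation}
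Let $\varrho$ be the probability measure which gives mass $G_{\beta_c-\mu t}(0,x)/\chi_{\mu t}$ to $x/\ell$. By \eqref{eq:DP}, its fourth moment is $O(\mu^{-2})$. Lemma \ref{lem:expansion} now gives, in $L^2(Q_{\delta/4})$,
\begin{equation}\label{eq:fixed}
\phi_t=\varrho*w_t-\frac{\gamma^{(\mu)}}{\kappa\mu}w_t^3+O(\mu^{-2})+O(\mu^{-1})\int|w_t(\cdot+y)-w_t|\,(\varrho*\varrho)(\mathrm dy)+o(1).
\end{equation}
In particular, $\phi_t=\varrho*w_t+O(\mu^{-1})+o(1)$. The infrared bound $\widehat G(k)\leq C|k|^{-2}$ shows that, for fixed $\mu$, the rescaled discrete gradient of $\varrho*w_t$ is bounded in $L^2$. Thus $(\varrho*w_t)$ is relatively compact in $L^2(Q_{\delta/4})$. As $\mu$ is arbitrary, so is $(\phi_t)$.

Let $\phi$ be a limit point and $\theta\in C_c^\infty(Q_{\delta/4})$. By Taylor's formula and lattice symmetry,
\begin{equation*}
\kappa\mu(\varrho*\theta-\theta)=K^{(\mu)}\Delta\theta+O(\mu^{-1})+o(1)
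\end{equation*}
uniformly. Multiply \eqref{eq:fixed} by $\kappa\mu\theta$, integrate, use \eqref{eq:w}, and let $t\to0$. We obtain
\begin{equation*}
\int\Big(K^{(\mu)}\phi\,\Delta\theta+\big(\kappa\lambda\phi+\mathsf h-\gamma^{(\mu)}\phi^3\big)\theta\Big)=O(\mu^{-1})+\epsilon_\mu,
\end{equation*}
where $\epsilon_\mu$ comes from the integral term in \eqref{eq:fixed}. Translations are continuous in $L^2$, and $\varrho*\varrho$ concentrates at $0$ as $\mu\to\infty$, uniformly in $t$. Hence $\epsilon_\mu\to0$, and \eqref{eq:GLraw} follows.
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{thm:GL}}]
We first work in the units of Proposition \ref{prop:box}. Consider Gibbs measures at $\beta_c+\lambda t$ whose fields satisfy $\ell^3h_{\lfloor\ell x\rfloor}\to\mathsf h(x)$ locally uniformly, and let $\tilde\Phi_t(x):=\ell\sigma_{\lfloor\ell x\rfloor}$. Around any point of the domain, take a box of radius $\lfloor\delta\ell\rfloor$ with $\delta$ small, and condition on the spins outside it. Let $\phi_t$ be the conditional expectation of $\tilde\Phi_t$. By \eqref{eq:DSS} and \eqref{eq:apG}, for $\theta$ supported in the corresponding cube $Q_{\delta/4}$,
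\begin{equation}\label{eq:var}
\mathbb E\Big|\int\theta\,(\tilde\Phi_t-\phi_t)\Big|^2\leq C\ell^{4-d}\|\theta\|_\infty^2 .
\end{equation}
Applying this to Fourier modes shows that $\tilde\Phi_t-\phi_t\to0$ in probability in $H^{-d}_{\rm loc}(Q_{\delta/4})$. Let $\mathcal S$ be the set of solutions of \eqref{eq:GLraw} in this cube which obey the uniform bound of Proposition \ref{prop:box}. It is compact in $L^2$ by elliptic regularity. Proposition \ref{prop:box} holds for any choice of boundary conditions, so the $L^2$ distance from $\phi_t$ to $\mathcal S$ tends to $0$ uniformly in the conditioning. Covering the domain by countably many cubes shows that $\tilde\Phi_t$ is tight, and that its limits solve \eqref{eq:GLraw} almost surely. It remains to identify $\gamma$ and $K$.

$\bullet$ Consider $\la\cdot\ra^+_{\beta_c+t}$. Its truncated two-point function satisfies the infrared bound \cite{FSS}, being the limit as $h\searrow0$ of that of the unique Gibbs measure. So $\int\theta\tilde\Phi_t$ has variance $O(\ell^{4-d})$, and $\tilde\Phi_t$ converges to the constant $\bar m$. By \eqref{eq:GLraw},
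\begin{equation}\label{eq:idg}
\gamma\bar m^2=\kappa .
\end{equation}

$\bullet$ Consider the Gibbs measure on $\Z^d$ at $\beta_c-t$ with $h_x=\eta\ell^{-3}\cos(kx_1/\ell)$. Let $\varrho$ be as above with $\mu=1$, and let $\hat\varrho$ be a limit point of $\int\cos(ky_1)\varrho(\mathrm dy)$. By \eqref{eq:DSS}, the limit fields are deterministic. By Lemma \ref{lem:expansion}, they equal $\eta\kappa^{-1}\hat\varrho\cos(kx_1)+O(\eta^3)$. Inserting this in \eqref{eq:GLraw} and letting $\eta\to0$ gives $\hat\varrho=(1+Kk^2/\kappa)^{-1}$. This holds for all $k$, and the fourth moments of $\varrho$ are bounded, so
\begin{equation}\label{eq:idK}
\xi_t^2/\ell^2\longrightarrow K/\kappa .
\end{equation}
In particular $K>0$.

By \eqref{eq:chi}, \eqref{eq:subseq} and \eqref{eq:idK}, passing to the units of the theorem amounts to writing $\phi(x)=\bar m\,\varphi(x\sqrt{\kappa/K})$, and replacing $\mathsf h(x)$ by $\kappa\bar m\,\mathsf h(x\sqrt{\kappa/K})$. By \eqref{eq:idg}, this turns \eqref{eq:GLraw} into \eqref{eq:GL}, which does not depend on the subsequence.
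\end{proof}

\begin{Rem}\label{rem:ui}
The proof shows that $\int\theta\Phi_t$ is bounded in $L^2$ for each test function $\theta$, so that expectations converge. It also shows that the limits are bounded when $\Omega=\R^d$ and $\mathsf h$ is bounded.
\end{Rem}

\section{Proof of Theorems \ref{thm:vdW} and \ref{thm:plus}}\label{sec:appl}

\subsection{The interface profile}

Let $\bar x$ be the reflection of $x$ through $\{x_d=0\}$. Following van Beijeren \cite{vB}, set $s_x:=(\sigma_x+\sigma_{\bar x})/2$ and $q_x:=(\sigma_x-\sigma_{\bar x})/2$ for $x_d\geq0$. On a symmetric graph, Lemma \ref{lem:sq} applies to these variables as soon as $h_x\geq|h_{\bar x}|$ for $x_d\geq0$. Imposing the Dobrushin boundary condition outside a symmetric set amounts to sending the $q$-fields there to infinity and removing some $s$-couplings. This increases $\la q_x\ra$.

Consequently, for $x_d>0$, $\la\sigma_x\ra^\pm_{V,\beta}$ decreases in the symmetric set $V$. So $m^\pm_\beta$ is well defined and depends only on $x_d$. It is odd and bounded by $\la\sigma_0\ra^+_\beta$. It is also non-decreasing, since by the FKG inequality, shifting $\Lambda_N$ and its boundary condition downwards increases the measure.

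We will compare $m^\pm_\beta$ with the profile of a state whose fluctuations are controlled. The next lemma is a quantitative expression of the absence of roughening, which is the theorem of Jiang and Lang \cite{JL}, and we do not claim it as new. Reflections orthogonal to an interface were used earlier in \cite{SV}. Write $\sigma(f):=\sum_xf_x\sigma_x$.

\begin{Lem}\label{lem:nu}
For every $\beta>\beta_c$, there is a zero-field Gibbs measure $\nu$ on $\Z^d$ such that:
\begin{enumerate}
\item[$(i)$] $\nu[\sigma_x]=m_\nu(x_d)$, where $m_\nu$ is non-decreasing and $m_\nu(-1)\leq0\leq m_\nu(0)$;
\item[$(ii)$] $m^\pm_\beta(z)\geq\frac12(m_\nu(z)-m_\nu(-z))$ for $z>0$;
\item[$(iii)$] $\log\nu\big[e^{\sigma(f)-\nu[\sigma(f)]}\big]\leq Cr^2\|f\|_2^2$ for every $f$ supported in $\Lambda_r$, $r\geq1$, with $C=C(d)$.
\end{enumerate}
\end{Lem}
\begin{proof}
Consider the slab $\Z^{d-1}\times[-L,L]$, with plus boundary condition on top, minus at the bottom, and field $L^{-2}(x_d+a)$. The pressure is convex in $a$, so it is differentiable at some $a\in(0,1)$. For this $a$, the Gibbs measure $\nu_L$ of the slab is unique by the FKG inequality \cite{LM}. It is therefore ergodic under horizontal translations, and it is the limit of the horizontally periodic measures. Let $\nu$ be a subsequential limit of $\nu_L$ as $L\to\infty$.

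$(i)$ View the boundary conditions as infinite fields. The field is non-decreasing in $x_d$, and by the FKG inequality so is the magnetisation. Reflecting through $\{x_d=0\}$ and flipping all spins decreases the field. Doing the same through $\{x_d=-1\}$ increases it. This gives the two signs.

$(ii)$ In a large periodic slab, remove the $s$-fields and impose the Dobrushin condition outside $\Lambda_N$. This increases $\la q_x\ra$. Let the period, $L$, and $N$ tend to infinity in this order.

$(iii)$ View the vertical columns as vector-valued spins on a $(d-1)$-dimensional torus. Gaussian domination \cite{FSS} holds for any single-site law. In the limit of large period it gives, for finitely supported $f$ with zero sum on each horizontal layer,
\begin{equation*}
\log\nu_L[e^{\sigma(f)}]\leq C\sum_z\int_{[-\pi,\pi]^{d-1}}\frac{|\hat f(k,z)|^2}{|k|^2}\,\mathrm dk,
\end{equation*}
where $\hat f$ is the horizontal Fourier transform. For $f$ supported in $\Lambda_r$, apply this to $f-f_N$, where $f_N$ is the average of the horizontal translates of $f$ by vectors of norm at most $N$. Since $|\hat f_N|\leq|\hat f|$ and $d-1\geq3$, the right-hand side is at most $Cr^2\|f\|_2^2$. Conclude with the ergodic theorem and Fatou's lemma, and let $L\to\infty$.
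\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{thm:vdW}}]
Let $\beta=\beta_c+t$. By Helly's theorem, along a subsequence, $m^\pm_\beta(\lfloor\xi_tz\rfloor)/m_t$ and $m_\nu(\lfloor\xi_tz\rfloor)/m_t$ converge to non-decreasing functions $\zeta^\pm$ and $\zeta$ with values in $[-1,1]$. By monotonicity and oddness, it suffices to prove that $\zeta^\pm(z)=\tanh(z/\sqrt2)$ for almost every $z>0$.

\paragraph{Upper bound.} Apply Theorem \ref{thm:GL} to limit points, as $N\to\infty$, of $\la\cdot\ra^\pm_{\Lambda_N,\beta}$. By Remark \ref{rem:ui}, we get a random bounded solution of $\Delta\varphi=\varphi^3-\varphi$ on $\R^d$ with $\mathbb E[\varphi(x)]=\zeta^\pm(x_d)$ almost everywhere. Such a solution satisfies $|\varphi|\leq1$ and Modica's inequality \cite{Mod}, $|\nabla\varphi|_2\leq(1-\varphi^2)/\sqrt2$. Hence, for $x_d=z>0$,
\begin{equation*}
\varphi(x)-\varphi(\bar x)\leq\sup_{a\in\R}\Big[\tanh\Big(a+\frac z{\sqrt2}\Big)-\tanh\Big(a-\frac z{\sqrt2}\Big)\Big]=2\tanh\Big(\frac z{\sqrt2}\Big).
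\end{equation*}
Taking expectations gives $\zeta^\pm(z)\leq\tanh(z/\sqrt2)$.

\paragraph{Lower bound.} By Lemma \ref{lem:nu}$(iii)$, the variance of $\int\theta\Phi_t$ under $\nu$ is $O(\ell^{4-d})$. So $\Phi_t$ converges to $\zeta(x_d)$, and Theorem \ref{thm:GL} gives $\zeta''=\zeta^3-\zeta$. By $(i)$, $\zeta(0)=0$. The quantity $(\zeta')^2-\frac12(1-\zeta^2)^2$ is constant, and the limits of $\zeta$ at $\pm\infty$ lie in $\{-1,0,1\}$. Therefore either $\zeta(z)=\tanh(z/\sqrt2)$ or $\zeta\equiv0$. In the first case, $(ii)$ concludes the proof.

Assume that $\zeta\equiv0$. Fix a non-zero $\theta\geq0$ in $C_c^\infty(\R^d)$, and set $f_x:=(m_t/\chi_t)\theta(x/\xi_t)$. For $\eta>0$, let $\nu_\eta$ be the probability measure proportional to $e^{\eta\sigma(f)}\nu$. The function $P(\eta):=\log\nu[e^{\eta(\sigma(f)-\nu[\sigma(f)])}]$ is convex and non-negative. By $(iii)$,
\begin{equation*}
\nu_\eta[\sigma(f)]-\nu[\sigma(f)]=P'(\eta)\leq P(2\eta)/\eta\leq C\eta\,\ell^{d-4}.
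\end{equation*}
So any limit $\varphi$ of $\Phi_t$ under $\nu_\eta$ satisfies $\mathbb E\int\theta\varphi\leq C\eta$.

On the other hand, $\nu_\eta$ stochastically dominates $\nu$, so $\varphi\geq0$. By Theorem \ref{thm:GL}, $-\Delta\varphi=\varphi-\varphi^3+\eta\theta$, and $\varphi>0$ by the strong maximum principle. Take a ball, with any centre, whose first Dirichlet eigenvalue is $1/2$. Let $e$ be the associated eigenfunction, with maximum $1$ at the centre. Let $s>0$ be the largest number such that $se\leq\varphi$. At a contact point, $\frac12\varphi=-\Delta(se)\geq-\Delta\varphi\geq\varphi-\varphi^3$, so that $s\geq\varphi\geq1/\sqrt2$ there. Hence $\varphi\geq1/\sqrt2$ at the centre, that is, everywhere. This is a contradiction for $\eta$ small.
\end{proof}

\subsection{Plus boundary conditions}

\begin{proof}[Proof of Theorem \textup{\ref{thm:plus}}]
Dilations below are centred at a fixed point of $\Omega$, which we write as $0$. If $u,v$ solve $\Delta u=u^3$ and blow up at the boundary, then for $r<1$ the function $rv(r\,\cdot)$ is a bounded solution on $\Omega$. By the maximum principle, it is at most $u$. Letting $r\to1$ proves uniqueness. Existence will follow from the rest of the proof.

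By \eqref{eq:DSS} and \eqref{eq:DP}, the variance of $\int\theta\Phi_t$ is $O(\ell^{4-d})$. By Theorem \ref{thm:GL}, every limit of $\Phi_t$ is thus a deterministic solution $u$ of $\Delta u=u^3$. We show that it blows up at the boundary.

Let $x\in\Omega_t$ be at Euclidean distance $r\geq1$ from the boundary of $\xi_t\Omega$. By convexity, the complement of $\xi_t\Omega$ contains a half-space at distance $r$ from $x$. The images of this half-space under the $2^dd!$ lattice symmetries fixing $x$ cover the complement of $x+\Lambda_{\lceil\sqrt d\,r\rceil}$. By the GHS inequality, the magnetisation is subadditive in a non-negative field, and hence in the set of spins frozen to $+1$. With \eqref{eq:onearm}, this gives
\begin{equation*}
2^dd!\,\la\sigma_x\ra^+_{\Omega_t,\beta_c}\geq\la\sigma_0\ra^+_{\Lambda_{\lceil\sqrt d\,r\rceil},\beta_c}\geq c/r .
\end{equation*}
Since $m_t\xi_t\asymp1$, we get $u(x)\geq c/\mathrm{dist}(x,\Omega^c)$, and so $u=u_\Omega$. By Remark \ref{rem:ui}, the rescaled magnetisation converges weakly to $u_\Omega$.

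Finally, fix $\varepsilon>0$ and let $\Omega^\pm:=(1\pm\varepsilon)\Omega$. For $v\in\Z^d$ with $|v|\leq c\varepsilon\xi_t$, one has $\Omega^-_t\subset\Omega_t+v\subset\Omega^+_t$, and therefore
\begin{equation*}
\la\sigma_{x+v}\ra^+_{\Omega^+_t,\beta_c}\leq\la\sigma_x\ra^+_{\Omega_t,\beta_c}\leq\la\sigma_{x+v}\ra^+_{\Omega^-_t,\beta_c}.
\end{equation*}
Average over $v$, let $t\to0$, and then let $\varepsilon\to0$, using $u_{r\Omega}=r^{-1}u_\Omega(\cdot/r)$. This gives pointwise convergence.
\end{proof}

\appendix
\section{A weak-field expansion}\label{app}

\begin{proof}[Proof of Lemma \textup{\ref{lem:expansion}}]
Let $\beta=\beta_c-s$. Consider a finite $V\subset\Z^d$, couplings $J\leq\beta$, and a field with $\|f\|_\infty\leq H$. By \eqref{eq:DSS}, $m_{V,J,|f|}\leq\chi H$. Lemma \ref{lem:cov} then gives
\begin{equation}\label{eq:A1}
0\leq G_{V,J}(x,y)-\la\sigma_x;\sigma_y\ra_{V,J,f}\leq\chi^2H^2(G*G)(x,y).
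\end{equation}
The middle term is the derivative with respect to $f_y$ of $\sum_zG_{V,J}(x,z)f_z-m_{V,J,f}(x)$. Interpolating between $f$ and the constant field $f_x$ thus produces the last error term of the lemma. By spin flip, it remains to treat a constant field $h\geq0$.

For $T\subset V$, let $W^{xy}_h(T):=Z^{xy,\emptyset}[\bC(x)=T]/Z^{\emptyset,\emptyset}[1]$ in the field $h$. Note that $\fg\notin\bC(x)$ on this event. The switching lemma and conditioning on the cluster give
\begin{equation}\label{eq:A2}
\la\sigma_x;\sigma_y\ra_h=\sum_TW_h^{xy}(T),\qquad\la\sigma_u\sigma_v;\sigma_y\ra_h=\sum_TW_h^{uy}(T)\,m_{V\setminus T,J,h}(v)+(u\leftrightarrow v).
\end{equation}
Moreover, $W_h^{xy}(T)=W_0^{xy}(T)e^{-2\Theta_h(T)}$, where
\begin{equation*}
\Theta_h(T):=\log\frac{\mathbf Z_{V,J,h}}{\mathbf Z_{V,J,0}}-\log\frac{\mathbf Z_{V\setminus T,J,h}}{\mathbf Z_{V\setminus T,J,0}}\geq0 .
\end{equation*}
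By \eqref{eq:A1},
\begin{equation*}
\sum_{y,T}|W_0^{uy}(T)-W_h^{uy}(T)|\leq\chi^4h^2,\qquad0\leq h\sum_zG_{V\setminus T,J}(v,z)-m_{V\setminus T,J,h}(v)\leq\chi^4h^3 .
\end{equation*}
Sum the second identity of \eqref{eq:A2} over $y$ and integrate in $h$. For some $b\in[0,\chi^2]$ independent of $h$, we obtain
\begin{equation}\label{eq:A3}
0\leq bh^2-\big(\la\sigma_u\sigma_v\ra_{V,J,h}-\la\sigma_u\sigma_v\ra_{V,J,0}\big)\leq\chi^5h^4 .
\end{equation}

Now take $J\equiv\beta$, and switch off linearly the couplings of the edges meeting $T$. This writes $\Theta_h(T)-|T|\log\cosh h$ as $\beta$ times an average of sums of at most $2d|T|$ energy differences of the form appearing in \eqref{eq:A3}. Hence there is $\theta(T)\in[0,C|T|\chi^2]$ with $0\leq\theta(T)h^2-\Theta_h(T)\leq C|T|\chi^5h^4$, and
\begin{equation*}
e^{-2\Theta_h(T)}=1-2\theta(T)h^2+O\big(|T|\chi^5h^4+|T|^2\chi^4h^4\big).
\end{equation*}
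The switching lemma gives $\sum_{y,T}W_0^{xy}(T)|T|\leq\chi^2$. By \cite[Proposition A.3]{AD}, whose proof applies to any finite graph,
\begin{equation*}
\sum_{T\ni u,v}W_0^{xy}(T)\leq G(x,u)G(u,v)G(v,y)+G(x,v)G(v,u)G(u,y),
\end{equation*}
so that $\sum_{y,T}W_0^{xy}(T)|T|^2\leq2\chi^3$. The first identity of \eqref{eq:A2} now yields
\begin{equation*}
\partial_hm_{V,\beta,h}(x)=\sum_yG_{V,\beta}(x,y)-3\gamma_V\chi^4h^2+O(\chi^7h^4),
\end{equation*}
for some $\gamma_V\in[0,C]$ independent of $h$. Integrate in $h$, and let $V\nearrow\Z^d$ along a subsequence on which $\gamma_V$ converges.
\end{proof}

\begin{thebibliography}{EGPS25}\small
\bibitem[Aiz82]{Aiz} M. Aizenman. Geometric analysis of $\varphi^4$ fields and Ising models. \emph{Comm. Math. Phys.} 86, 1982.
\bibitem[ABF87]{ABF} M. Aizenman, D. Barsky, and R. Fern\'andez. The phase transition in a general class of Ising-type models is sharp. \emph{J. Stat. Phys.} 47, 1987.
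\bibitem[AD21]{AD} M. Aizenman and H. Duminil-Copin. Marginal triviality of the scaling limits of critical 4D Ising and $\phi^4_4$ models. \emph{Ann. of Math.} 194, 2021.
\bibitem[ADS15]{ADS} M. Aizenman, H. Duminil-Copin, and V. Sidoravicius. Random currents and continuity of Ising model's spontaneous magnetization. \emph{Comm. Math. Phys.} 334, 2015.
\bibitem[AF86]{AF} M. Aizenman and R. Fern\'andez. On the critical behavior of the magnetization in high-dimensional Ising models. \emph{J. Stat. Phys.} 44, 1986.
\bibitem[vB75]{vB} H. van Beijeren. Interface sharpness in the Ising system. \emph{Comm. Math. Phys.} 40, 1975.
\bibitem[BZ83]{BZ} J. Brankov and V. Zagrebnov. On the description of the phase transition in the Husimi--Temperley model. \emph{J. Phys. A} 16, 1983.
\bibitem[CH58]{CH} J. Cahn and J. Hilliard. Free energy of a nonuniform system. I. \emph{J. Chem. Phys.} 28, 1958.
\bibitem[CHI15]{CHI} D. Chelkak, C. Hongler, and K. Izyurov. Conformal invariance of spin correlations in the planar Ising model. \emph{Ann. of Math.} 181, 2015.
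\bibitem[DSS23]{DSS} J. Ding, J. Song, and R. Sun. A new correlation inequality for Ising models with external fields. \emph{Probab. Theory Related Fields} 186, 2023.
\bibitem[Dob72]{Dob} R. Dobrushin. Gibbs state describing coexistence of phases for a three-dimensional Ising model. \emph{Theory Probab. Appl.} 17, 1972.
\bibitem[DP25]{DP} H. Duminil-Copin and R. Panis. New lower bounds for the (near) critical Ising and $\varphi^4$ models' two-point functions. \emph{Comm. Math. Phys.} 406, 2025. arXiv:2404.05700.
\bibitem[EGPS25]{EGPS} D. van Engelenburg, C. Garban, R. Panis, and F. Severo. One-arm exponents of the high-dimensional Ising model. arXiv:2510.23423.
\bibitem[FdG78]{FdG} M. Fisher and P.-G. de Gennes. Ph\'enom\`enes aux parois dans un m\'elange binaire critique. \emph{C. R. Acad. Sci. Paris B} 287, 1978.
\bibitem[FSS76]{FSS} J. Fr\"ohlich, B. Simon, and T. Spencer. Infrared bounds, phase transitions and continuous symmetry breaking. \emph{Comm. Math. Phys.} 50, 1976.
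\bibitem[Geo11]{Geo} H.-O. Georgii. \emph{Gibbs Measures and Phase Transitions}. De Gruyter, second edition, 2011.
\bibitem[Gin61]{Gin} V. Ginzburg. Some remarks on phase transitions of the second kind and the microscopic theory of ferroelectric materials. \emph{Soviet Phys. Solid State} 2, 1961.
\bibitem[JL26]{JL} J. Jiang and S. Lang. No roughening transition for the Ising model on $\Z^d$ with $d\geq4$. arXiv:2611.27805.
\bibitem[Leb74]{Leb} J. Lebowitz. GHS and other inequalities. \emph{Comm. Math. Phys.} 35, 1974.
\bibitem[LM72]{LM} J. Lebowitz and A. Martin-L\"of. On the uniqueness of the equilibrium state for Ising spin systems. \emph{Comm. Math. Phys.} 25, 1972.
\bibitem[LP66]{LP} J. Lebowitz and O. Penrose. Rigorous treatment of the van der Waals--Maxwell theory of the liquid-vapor transition. \emph{J. Math. Phys.} 7, 1966.
\bibitem[Lie80]{Lie} E. Lieb. A refinement of Simon's correlation inequality. \emph{Comm. Math. Phys.} 77, 1980.
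\bibitem[MM77]{MM} A. Messager and S. Miracle-Sol\'e. Correlation functions and boundary conditions in the Ising ferromagnet. \emph{J. Stat. Phys.} 17, 1977.
\bibitem[Mod85]{Mod} L. Modica. A gradient bound and a Liouville theorem for nonlinear Poisson equations. \emph{Comm. Pure Appl. Math.} 38, 1985.
\bibitem[Mou21]{Mou} J.-C. Mourrat. Hamilton--Jacobi equations for mean-field disordered systems. \emph{Ann. H. Lebesgue} 4, 2021.
\bibitem[Pan24]{Pan24} R. Panis. The incipient infinite cluster of the FK-Ising model in dimensions $d\geq3$ and the susceptibility of the high-dimensional Ising model. arXiv:2406.15243.
\bibitem[Pan26]{Pan26} R. Panis. Mass scaling of the near-critical Ising model in dimensions $d\geq4$. arXiv:2608.24868.
\bibitem[Pre09]{Pre} E. Presutti. \emph{Scaling Limits in Statistical Mechanics and Microstructures in Continuum Mechanics}. Springer, 2009.
\bibitem[SV07]{SV} S. Shlosman and Y. Vignaud. Dobrushin interfaces via reflection positivity. \emph{Comm. Math. Phys.} 276, 2007.
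\bibitem[Sim80]{Sim} B. Simon. Correlation inequalities and the decay of correlations in ferromagnets. \emph{Comm. Math. Phys.} 77, 1980.
\bibitem[vdW93]{vdW} J. D. van der Waals. The thermodynamic theory of capillarity under the hypothesis of a continuous variation of density (1893). English translation: \emph{J. Stat. Phys.} 20, 1979.
\end{thebibliography}

\end{document}
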